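\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3.5cm,bottom=3.5cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OA}{\mathcal{O}_A}
\newcommand{\G}{\mathsf{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\wt}{\widetilde}
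\newcommand{\wh}{\widehat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Exact coupling of minor processes]{Exact coupling of the Wigner and Gaussian minor processes at the edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the largest eigenvalues of a Wigner minor process can be coupled with those of the GOE or GUE minor process so that, almost surely, the two sequences are \emph{equal} from some index on. Besides finite moments we assume only a Doeblin condition on the off-diagonal entries, and the coupling matches the top $N^c$ eigenvalues of the $N$-th minor. Thus the entire tail $\sigma$-field of the edge is universal; the law of fractional logarithm is one of its events. For arbitrary entry distributions with finite moments, discrete ones included, we prove a Koml\'os--Major--Tusn\'ady type theorem: under a single coupling, all eigenvalues of all normalised minors agree with their Gaussian counterparts up to $N^{-1+\epsilon}$. This exponent is optimal. The proofs add one row at a time, and use neither Dyson Brownian motion nor Green function comparison.
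\end{abstract}

\maketitle

{\footnotesize
\noindent\textit{Keywords:} Wigner minor process, exact coupling, strong invariance principle, law of fractional logarithm.

\noindent\textit{2020 Mathematics Subject Classification:} 60B20, 60F15, 60F17.\par}

\section{Introduction and main results}

Take an infinite real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) array with independent standardised entries, and let $\lambda_1^{(N)}$ be the largest eigenvalue of its $N\times N$ corner. The variables
\[
\Lambda_N:=N^{1/6}\big(\lambda_1^{(N)}-2\sqrt N\big)
\]
converge in law to the Tracy--Widom distribution \cite{TW1,TW2,Sos,EYY}, which plays the role of the central limit theorem. Kalai \cite{Kalai} asked what takes the place of the law of the iterated logarithm. The answer is the \emph{law of fractional logarithm}: almost surely,
\begin{equation}\label{LFL}
\liminf_{N\to\infty}\frac{\Lambda_N}{(\log N)^{1/3}}=-\Big(\frac8\beta\Big)^{1/3},\qquad
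\limsup_{N\to\infty}\frac{\Lambda_N}{(\log N)^{2/3}}=\Big(\frac1{2\beta}\Big)^{2/3}.
\end{equation}
For the GUE it is due to Paquette and Zeitouni \cite{PZ} and to Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK}. Bao, Cipolloni, Erd\H{o}s, Henheik and Kolupaiev \cite{LFL} proved it for all Wigner arrays with finite moments. Versions for Gaussian $\beta$-corners and for complex sample covariance matrices appeared in \cite{BaoXu,Yang}.

For sums of independent variables, the universality of the iterated logarithm has a structural explanation. Strassen \cite{Strassen} showed that the whole trajectory of a random walk can be coupled to stay near a Gaussian one, and Koml\'os, Major and Tusn\'ady \cite{KMT} found the best possible distance. Almost sure limit laws then need to be proved only in the Gaussian case. The universality of \eqref{LFL} raises the same question for random matrices: is the whole trajectory $(\Lambda_N)_{N\ge1}$ universal, and to what precision?

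Our main result is that, under a mild smoothness condition, no error is needed at all. The Wigner array can be coupled with a Gaussian array so that their largest eigenvalues \emph{coincide for all large $N$}. This has no counterpart for random walks, where the tail of the trajectory determines the law of the steps. Without smoothness exact agreement may be impossible, and we obtain instead a strong approximation with error $N^{-1/3+\epsilon}$ for $\Lambda_N$, which extends to the full spectrum of every minor.

Earlier universality results for the joint law of the minors concern weak limits on a window of levels. Huang \cite{Huang} treated a bounded number of consecutive minors. Sodin \cite{Sodin} and the authors of \cite{LFL} in \cite{minor} treated the scale $N^{2/3}$ on which the edge decorrelates, identified for the GUE in \cite{FN}. Beyond this scale, \cite{minor,LFL} prove the asymptotic independence of two levels. Precise couplings of eigenvalues are known for a single matrix after it has been evolved by Dyson Brownian motion \cite{BEYY,Bou,LX}. These results do not provide a coupling of all levels at once.

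\medskip

To see why exact agreement is possible, pass from level $n$ to level $n+1$. To leading order the top eigenvalue increases by $n^{-1/2}|\langle u_1,a\rangle|^2$, where $u_1$ is the top eigenvector and $a$ is the new column. This is the observation behind the martingale argument of \cite{LFL}. As $u_1$ is delocalised, the law of the increment is very close to a $\chi^2$ law. If the relative errors of the densities are square summable in $n$, then, as in Kakutani's theorem, the late parts of the two trajectories are close in total variation.

The obstacle is that the top eigenvalue does not evolve autonomously. Displacing the other eigenvalues by $\Delta$ changes its speed by a relative amount $\Delta n^{-1/6}$. Square summability therefore requires the \emph{entire} spectra to stay within $\Delta\ll n^{-1/3}$ of each other, far below the edge fluctuation scale $n^{-1/6}$. Our proof has three parts.

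\begin{itemize}
\item[(i)] \emph{Gaussian approximation of one row.} We couple the coordinates of $a$ in the eigenbasis with a Gaussian vector, with errors that decrease towards the edges. We use the martingale embedding method of Eldan, Mikulincer and Zhai \cite{EMZ}, with a triangular square root of the covariance in place of the symmetric one.
\item[(ii)] \emph{Stability.} We show that these errors do not accumulate. Mesoscopic averages of the eigenvalue differences are controlled along characteristics, by a discrete analogue of Bourgade's observable \cite{Bou}; see \cite{HL,HXX} for the method of characteristics in continuous and discrete time. A maximum principle in the spirit of \cite{BY} converts this into a bound on each eigenvalue. Nearly colliding eigenvalues are grouped into small matrix blocks, so that no level repulsion is needed.
\item[(iii)] \emph{Steering.} We perturb the Gaussian dynamics, at a summable cost in entropy, so that its top eigenvalues merge with the Wigner ones and stay merged. The idea of steering finitely many modes comes from asymptotic couplings for stochastic PDEs \cite{Hairer}. Here it rests on a local limit theorem whose relative error is about $n^{-2/3}$, because the terms of orders $n^{-1/3}$ and $n^{-1/2}$ cancel.
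\end{itemize}
The closest predecessor of (ii) is the work of Bao and Xu \cite{BaoXu}. They drive two Gaussian corners processes by the same noise and show that their distance drops below $n^{-1/6-\omega}$ for some $\omega>0$. In our setting the two noises are different, and the distance we reach is $n^{-1/2+\epsilon}$.

\subsection{Main results}
We work in the setting of \cite{LFL}. Let $\mathbf F=\R$ for $\beta=1$ and $\mathbf F=\C$ for $\beta=2$.

\begin{definition}[Wigner array]\label{def:wigner}
A Wigner array is a Hermitian array $X=(x_{ij})_{i,j\in\N}$ over $\mathbf F$ whose entries $(x_{ij})_{i\le j}$ are independent and centred, with $\E x_{ii}^2=2/\beta$, with $\E|x_{ij}|^2=1$ and $\E x_{ij}^2=2-\beta$ for $i<j$, and with $\sup_{i,j}\E|x_{ij}|^p<\infty$ for every $p$. It satisfies the \emph{Doeblin condition} if there are $p_0>0$ and balls $\mathcal B_{ij}\subset\mathbf F$ of radius $p_0$ such that
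\begin{equation}\label{doeblin}
\Prob[x_{ij}\in E]\ge p_0\,\mathrm{Leb}(E\cap\mathcal B_{ij})\qquad\text{for all $i<j$ and all Borel sets $E\subset\mathbf F$}.
\end{equation}
\end{definition}

For identically distributed entries, \eqref{doeblin} asks only that some component of the law has a density bounded below on some ball. We write $\lambda^{(N)}_1\ge\dots\ge\lambda^{(N)}_N$ for the eigenvalues of the unnormalised corner $X^{(N)}=(x_{ij})_{i,j\le N}$. In the two theorems, $\mu^{(N)}_i$ denotes the same quantity for the Gaussian (GOE or GUE) array of the same symmetry class.

\begin{theorem}[Exact coupling]\label{thm:exact}
There is a universal constant $c>0$ with the following property. Every Wigner array satisfying \eqref{doeblin} can be coupled with the Gaussian array so that, for some almost surely finite random index $N_*$,
\[
\lambda_i^{(N)}=\mu_i^{(N)}\qquad\text{for all } N\ge N_*\text{ and all } i\le N^c .
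\]
Moreover, $\Prob[N_*>N]\lesssim N^{-1/24}$.
\end{theorem}

\begin{theorem}[Strong approximation]\label{thm:strong}
Every Wigner array can be coupled with the Gaussian array so that, for all $\epsilon,D>0$ and all $N\ge N_0(\epsilon,D)$,
\[
\Prob\Big[\max_{i\le N}\big|\lambda_i^{(N)}-\mu_i^{(N)}\big|>N^{-1/2+\epsilon}\Big]\le N^{-D}.
\]
In particular, the maximum is almost surely at most $N^{-1/2+o(1)}$ as $N\to\infty$.
\end{theorem}

For the normalised matrices $N^{-1/2}X^{(N)}$ the error is $N^{-1+\epsilon}$. For $\Lambda_N$ it is $N^{-1/3+\epsilon}$, so the rate that Schnelli and Xu \cite{SX} proved for a single distribution function holds pathwise, for all minors together. The universality of \eqref{LFL} is an immediate consequence. The next corollary is proved in Section~\ref{sec:cor}.

\begin{corollary}[Universality of all tail events]\label{cor:tail}
Assume \eqref{doeblin}.
\begin{itemize}
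\item[(a)] The restriction of the law of $(\Lambda_N)_{N\ge1}$ to the tail $\sigma$-field of $\R^{\N}$ depends only on $\beta$. In particular, for every real sequence $(b_N)$, the probability that $\Lambda_N>b_N$ infinitely often is universal, and so is the probability that $\Lambda_N<b_N$ infinitely often.
\item[(b)] If $\beta=2$, then on an extension of the probability space there are independent standard Brownian motions $B_1,B_2,\dots$ such that, almost surely, for all large $N$,
\[
\lambda_1^{(N)}=\max_{0=t_0\le t_1\le\dots\le t_N=1}\ \sum_{i=1}^N\big(B_i(t_i)-B_i(t_{i-1})\big).
\]
\end{itemize}
\end{corollary}

\begin{remark}[Sharpness]\label{rem:sharp}
Theorem~\ref{thm:exact} needs some smoothness, since for discrete entries $\lambda_1^{(N)}$ takes countably many values. It cannot extend to all eigenvalues, since the traces of consecutive minors reveal the diagonal entries. Our constant $c$ is small, and we do not determine its best value. The exponent $1/2$ in Theorem~\ref{thm:strong} is optimal, as we show in Section~\ref{sec:cor}.
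\end{remark}

\subsection{Notations}
The relations $\lesssim$, $\sim$ and $\OO(\cdot)$ hide constants independent of the matrix size, and $f\ll g$ means $f/g\to0$. All estimates are for large $n$. A quantity is \emph{negligible} if it is $\OO(n^{-D})$ for every $D$. An event holds \emph{with very high probability} (w.v.h.p.) if its complement has negligible probability. We discard such complements from expectations of variables with polynomially bounded moments without comment.

We fix a small $\epsilon>0$ and put
\[
A=A_n:=n^{\epsilon}.
\]
We write $f\preceq g$ or $f=\OA(g)$ if $|f|\le A^Cg$. The exponent $C$ is a numerical constant, except in Section~\ref{sec:stab}, where it may depend on the parameter $C_0$. It never depends on $\epsilon$, on the law of $X$, or on the parameters $C_1,C_2$ introduced below. The parameters are chosen in the order $C_2,C_0,C_1,\epsilon$.

For probability measures we write $P\approx_rQ$ if, uniformly over measurable $f$ with values in $[0,1]$,
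\[
|Pf-Qf|\le r\,Qf+\text{negligible}.
\]
This relation survives mixing over $P$ and applying a Markov kernel to both sides. For small $r$ it is symmetric and transitive, up to a constant factor in $r$. The total variation distance is $d_{\rm TV}$. Square roots of vectors are taken entrywise.

\section{Proof of Theorems \ref{thm:exact} and \ref{thm:strong}}

This section reduces both theorems to Propositions~\ref{prop:row}, \ref{prop:stab} and~\ref{prop:steer}, which correspond to the parts (i)--(iii) above and are proved in Sections~\ref{sec:row}--\ref{sec:steer}.

\subsection{Adding one row}
For a decreasing vector $\lambda\in\R^n$, weights $w\in[0,\infty)^n$ and $h\in\R$, let $\Psi(\lambda,w,h)\in\R^{n+1}$ be the decreasing vector of eigenvalues of
\[
\begin{pmatrix}\diag\lambda&\sqrt w\\ \sqrt w^{\,T}&h\end{pmatrix}.
\]
The characteristic polynomial of this matrix is $F(z)\prod_j(z-\lambda_j)$, with the \emph{secular function}
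\begin{equation}\label{secular}
F(z):=z-h-\sum_{j=1}^n\frac{w_j}{z-\lambda_j}.
\end{equation}
Let $U=(u_1,\dots,u_n)$ be an orthonormal eigenbasis of $X^{(n)}$ and let $a=(x_{l,n+1})_{l\le n}$. Then
\begin{equation}\label{dyn}
\lambda^{(n+1)}=\Psi(\lambda^{(n)},w,h),\qquad w_j=|\langle u_j,a\rangle|^2,\quad h=x_{n+1,n+1}.
\end{equation}
For the Gaussian array, $(w,h)$ is independent of $X^{(n)}$ and has the law $\G_n$ under which all coordinates are independent, $\beta w_j$ is $\chi^2_\beta$-distributed and $h$ is $\mathcal N(0,2/\beta)$. So the Gaussian minor process is the Markov chain \eqref{dyn} driven by $\G_n$.

Define $q_j$ by $\frac{n}{2\pi}\int_{q_j/\sqrt n}^2\sqrt{4-x^2}\,\dif x=j-\frac12$, and set
\[
\theta_j:=\Big(\frac{\min(j,n+1-j)}{n}\Big)^{1/3},\qquad s_j:=\frac1{\sqrt n\,\theta_j}.
\]
Then $q_i-q_j\sim(j-i)s_j$ for $i<j\le n/2$. We call $\lambda$ \emph{rigid} if $|\lambda_j-q_j|\le As_j$ for all $j$. We call $X^{(n)}$ \emph{regular} if $\lambda^{(n)}$ is rigid and $\max_j\|u_j\|_\infty\le A/\sqrt n$. By eigenvalue rigidity and eigenvector delocalisation \cite{EYY,EKYY,BGK}, $X^{(n)}$ is regular w.v.h.p.

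For $f\in\C^n$ put $\varphi[f]:=\sum_jf_j(w_j-1)=a^*Ra-\Tr R$, where $R=U(\diag f)U^*$. Conditionally on a regular $X^{(n)}$, we have $\E\varphi[f]=0$ and
\begin{equation}\label{quad}
|\varphi[f]|\le A\|f\|_2\ \text{ w.v.h.p.},\qquad
\E\,\varphi[f]\varphi[f']=\frac2\beta\sum_jf_jf_j'+\OA\Big(\frac{\|f\|_1\|f'\|_1}{n}\Big).
\end{equation}
The first bound is the standard large deviation estimate for quadratic forms \cite{BGK}. In the second, the error equals $\sum_l(\E|a_l|^4-1-2/\beta)R_{ll}R'_{ll}$, and $|R_{ll}|\le A^2\|f\|_1/n$. Both statements also hold under $\G_n$.

\begin{lemma}[Sums over a rigid spectrum]\label{lem:sums}
Let $\lambda$ be rigid, $\Re z\ge0$ and $|z|\lesssim\sqrt n$. Put $d=\mathrm{dist}(z,[-2\sqrt n,2\sqrt n])$, $\vartheta_z=|z/\sqrt n-2|^{1/2}$ and $L=\sqrt n\,\vartheta_zd$. If $L\ge A^2$, then $|\lambda_j-q_j|\ll|z-q_j|$ for all $j$, and
\begin{gather*}
\sum_j\frac1{|z-\lambda_j|}\lesssim\sqrt n\log n,\qquad
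\sum_j\frac1{|z-\lambda_j|^2}\lesssim\frac L{d^2},\qquad
\Big|\sum_j\frac1{z-\lambda_j}-S_n(z)\Big|\lesssim\frac Ad,\\
\sum_j\frac{\theta_j^2}{|z-\lambda_j|^2}\lesssim1+\frac{\vartheta_z^2L}{d^2},\qquad
\sum_j\frac{\theta_j^2}{|z-\lambda_j|^4}\lesssim\frac{\vartheta_z^2L}{d^4},
\end{gather*}
where $S_n(z)=\frac12(z-\sqrt{z^2-4n})$ with the branch that vanishes at infinity.
\end{lemma}

\begin{proof}
If $\theta_j\ge c\vartheta_z$, then $s_j\lesssim d/L$. Otherwise, for small $c$, we have $|z-q_j|\gtrsim\sqrt n\vartheta_z^2\gtrsim L^{2/3}s_1$. This proves the first claim, so $\lambda_j$ may be replaced by $q_j$ in the positive sums. The points $q_j$ with $\theta_j\le C\vartheta_z$ have spacing $\gtrsim d/L$, and the others satisfy $|z-q_j|\gtrsim\sqrt n\theta_j^2$. Summing over the two groups gives the four bounds on positive sums. The error in the comparison with $S_n$ is $\OO(A\sum_js_j|z-q_j|^{-2})=\OO(A/d)$.
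\end{proof}

\subsection{Stability: Proof of Theorem \ref{thm:strong}}
The first proposition compares the weights in \eqref{dyn} with Gaussian ones.

\begin{proposition}[Gaussian approximation of one row]\label{prop:row}
Conditionally on $X^{(n)}$, the pair $(a,h)$ can be coupled with a pair $(g,\wt h)$ of law $\G_n$, in a way that does not depend on $\epsilon$, such that the following holds. If $X^{(n)}$ is regular, then for all $j\le n$ and $f\in\C^n$,
\begin{equation}\label{row}
\E\big(\sqrt{w_j}-\sqrt{g_j}\big)^2\preceq\theta_j^2,\qquad
\E\Big|\sum_jf_j(w_j-g_j)\Big|^2\preceq\sum_j\theta_j^2|f_j|^2 .
\end{equation}
\end{proposition}

The second proposition says that errors of this size do not accumulate. We state it with enough room for the steering. Given $C_0,C_1>0$ and a starting level $N$, let $\nu=1$ or $\nu=n^{1/12}$, and define for $n\ge N$
\begin{equation}\label{param}
\ell:=A^{C_1},\qquad B=B_n:=N^{1/3}\nu\,\ell^6,\qquad\Delta=\Delta_n:=\frac{B}{\sqrt n},\qquad r=r_n:=A^{C_0}Bn^{-2/3}.
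\end{equation}
Let $(\mathcal F_n)$ be a filtration such that $X^{(n)}$ is $\mathcal F_n$-measurable and the remaining entries of $X$ are independent of $\mathcal F_n$. Consider an adapted process
\[
\mu^{(n+1)}=\Psi(\mu^{(n)},g,\wt h),\qquad n\ge N,
\]
where $(g,\wt h)$ depends on $n$ and is $\mathcal F_{n+1}$-measurable. Put $\delta=\delta^{(n)}:=\lambda^{(n)}-\mu^{(n)}$, and let $\fe$ be the first $n\ge N$ with $\|\delta^{(n)}\|_\infty>\Delta_n$. The following conditions are understood conditionally on $\mathcal F_n$.
\begin{itemize}
\item[(S1)] $\mathrm{Law}(g,\wt h)\approx_r\G_n$, and the $L^p$ norms of $g_j$ and $\wt h$ are $\OO(n)$ for every $p$.
\item[(S2)] The bounds \eqref{row} hold with $\preceq$ replaced by $\le A^{C_0}\nu^2$ times the right-hand sides.
\item[(S3)] If $|\delta_j|\ge\Delta/2$, then $\sgn(q_j\delta_j)(\E g_j-1)\ge-A^{C_0}\theta_j^2$.
\end{itemize}
The last condition prevents a bias of the weights from enlarging a difference that is already large.

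\begin{proposition}[Stability]\label{prop:stab}
For every $C_0$ there is $C_1$ such that the following holds for all sufficiently small $\epsilon$, depending only on $C_0$. Let $\ft$ be a stopping time such that $X^{(n)}$ is regular and $\mu^{(n)}$ is rigid for $N\le n<\ft$, and such that \textnormal{(S1)--(S3)} hold for $N\le n<\ft\wedge\fe$. Then $\Prob[\fe<\ft]=\OO(N^{-D})$ for every $D$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Start from an independent Gaussian $\mu^{(1)}$ and use Proposition~\ref{prop:row} at every step. Then $(\mu^{(n)})$ is the Gaussian minor process, and we complete it to a Gaussian array by sampling from the conditional law. Given a large $T$, take $N=\lceil T^\epsilon\rceil$ and $\nu=1$. Let $\ft$ be the first $n\ge N$ at which $X^{(n)}$ is not regular or $\mu^{(n)}$ is not rigid. Conditions (S1)--(S3) hold with a numerical $C_0$. Hence $\ft=\fe=\infty$ outside an event of probability $\OO(T^{-D})$ for every $D$, and then $\|\delta^{(T)}\|_\infty\le\Delta_T\le T^{-1/2+(6C_1+1)\epsilon}$. The coupling does not depend on $\epsilon$, which is arbitrarily small.
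\end{proof}

\subsection{Blocks of eigenvalues}
An index $k\le n/4$ is an \emph{$m$-cut} of $\lambda$ if $\lambda_k-\lambda_{k+1}\ge ms_k/A$, and a \emph{cut} is a $1$-cut. If $\lambda$ is rigid, every interval of length $A^2/2$ in $[1,n/4]$ contains an $8$-cut. Indeed, for $j-i\sim A^2$ we have $s_i\lesssim A^{2/3}s_j$, so rigidity gives $\lambda_i-\lambda_j\gtrsim A^2s_j$, and one of the gaps in between is $\gtrsim s_j\gtrsim A^{-2/3}s_i$.

A \emph{block} is an interval of integers $I=(k,k']$ with $|I|\le4A^2$, where $k'$ is a cut and $k$ is a cut or zero. Put $\theta_I:=\theta_{k'}$, so that $\theta_I/A\le\theta_i\le\theta_I$ for $i\in I$. Let $\mathcal C_I$ be the contour formed by the points at distance $s_{k'}/(2A)$ from $[\lambda_{k'},\lambda_{k+1}]$, and define
\[
\bar F_I(z):=z-\sum_{j\notin I}\frac1{z-\lambda_j},\qquad
\varphi_I(z):=h+\sum_{j\notin I}\frac{w_j-1}{z-\lambda_j},\qquad
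m_i:=\frac{\sqrt n}{\bar F_I(\lambda_i)}\quad(i\in I).
\]
If $|F-\sqrt n|\le\sqrt n/2$ on $\mathcal C_I$, we call $(w,h)$ \emph{admissible} for $I$ and define the \emph{effective weights}
\begin{equation}\label{omega}
\omega_i=\omega_i(\lambda,w,h):=\frac{\sqrt n\,w_i}{Q(\lambda_i)}\quad(i\in I),\qquad
Q(z):=\exp\Big(\frac1{2\pi\ii}\oint_{\mathcal C_I}\frac{\log F(u)}{u-z}\,\dif u\Big).
\end{equation}
Otherwise we set $\omega_i:=w_i$. The next lemma shows that a block evolves by an exact rank one update.

\begin{lemma}[Update of a block]\label{lem:block}
Let $\lambda$ be rigid and let $I$ be a block with $\theta:=\theta_I\le A^{-C}$ for a sufficiently large $C$.
\begin{itemize}
\item[(a)] On and inside $\mathcal C_I$ we have $\bar F_I=\sqrt n(1+\OA(\theta))$ and
\[
\sum_{j\notin I}\frac1{|z-\lambda_j|}\preceq\sqrt n,\qquad
\sum_{j\notin I}\frac1{|z-\lambda_j|^2}\preceq n\theta^2,\qquad
\sum_{j\notin I}\frac{\theta_j^2}{|z-\lambda_j|^2}\preceq1+n\theta^4.
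\]
\item[(b)] If $(w,h)$ is admissible, then $(\Psi_i(\lambda,w,h))_{i\in I}$ is the spectrum of $\diag\lambda_I+n^{-1/2}\sqrt\omega\sqrt\omega^{\,T}$, and it lies inside $\mathcal C_I$.
\item[(c)] Call $(w,h)$ \emph{typical} if $w_i=\OA(1)$ for $i\in I$ and $\varphi_I=\OA(\sqrt n\theta)$ on $\mathcal C_I$. A typical pair is admissible, and
\begin{equation}\label{Qexp}
\frac{\sqrt n}{Q(\lambda_i)}=m_i\Big(1+\frac{\varphi_I(\lambda_i)}{\sqrt n}+\OA(\theta^2)\Big),\qquad i\in I.
\end{equation}
This part holds for complex weights as well.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Assume $\Im z\ge0$ and apply Lemma~\ref{lem:sums} at $z'=z+\ii A^3s_{k'}$. There $A^3\lesssim L\preceq1$, $\vartheta_{z'}\preceq\theta$ and $d\gtrsim s_{k'}$. For $j\notin I$ we have $|z-\lambda_j|\ge s_{k'}/(2A)$, hence $|z'-\lambda_j|\preceq|z-\lambda_j|$. This gives the three bounds. Also $z'-S_n(z')=\sqrt n(1+\OO(\vartheta_{z'}))$, and dropping the terms $j\in I$ and moving back to $z$ costs $\OA(\sqrt n\theta)$.

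(b) For real $z\notin\{\lambda_j\}$, the Schur complement shows that the number of new eigenvalues above $z$ is $\#\{j:\lambda_j>z\}+\mathbf 1(F(z)<0)$. Since $F>0$ at both real points of $\mathcal C_I$, the new eigenvalues inside $\mathcal C_I$ are exactly the $\Psi_i$ with $i\in I$. The function $R(z)=\prod_{i\in I}(z-\Psi_i)/(z-\lambda_i)$ is analytic and nonzero outside the contour, with $R(\infty)=1$, and $F/R$ is analytic and nonzero inside. By Cauchy's formula, $F/R=Q$. Comparing residues gives $R(z)=1-n^{-1/2}\sum_{i\in I}\omega_i/(z-\lambda_i)$, which is the claim. Note that $Q(\lambda_i)>0$ by reflection symmetry.

(c) Write $F=\bar F_I-\varphi_I-S$ with $S(z)=\sum_{i\in I}w_i/(z-\lambda_i)$. On the contour $S=\OA(\sqrt n\theta)$. So the pair is admissible, and $\log F=\log(\bar F_I-\varphi_I)-S/\sqrt n+\OA(\theta^2)$ there. The first term is analytic inside the contour. The second contributes nothing to \eqref{omega}, as one sees by moving the contour to infinity. Hence $Q(\lambda_i)=(\bar F_I-\varphi_I)(\lambda_i)(1+\OA(\theta^2))$, and \eqref{Qexp} follows from (a).
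\end{proof}

By \eqref{quad} and a net argument on $\mathcal C_I$, the Wigner pair $(w,h)$ is typical w.v.h.p.\ if $X^{(n)}$ is regular. So is any pair $(g,\wt h)$ satisfying (S1) with $r\le1$. By (b), the effective weights of an admissible pair are polynomially bounded. Moreover $\E w_i\varphi_I(\lambda_i)=\OA(n^{-1/2})$ by \eqref{quad}, while the same expectation vanishes under $\G_n$. Therefore \eqref{Qexp} gives
\begin{equation}\label{Eomega}
\E\,\omega_i(\lambda,w,h)=m_i+\OA(\theta^2),\qquad
\E\,\omega_i(\lambda,g,\wt h)=m_i\,\E g_i+\OA(\theta^2+r\theta).
\end{equation}
If $I$ is a block of both $\lambda$ and $\mu=\lambda-\delta$, and $\wt m_i$ is defined from $\mu$, then direct subtraction yields
\begin{equation}\label{mdiff}
m_i-\wt m_i=-\frac{m_i\wt m_i}{\sqrt n}\bigg(\delta_i+\sum_{j\notin I}\frac{\delta_i-\delta_j}{(\lambda_i-\lambda_j)(\mu_i-\mu_j)}\bigg).
\end{equation}

\subsection{Steering: Proof of Theorem \ref{thm:exact}}
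The steering acts on the time scale
\[
\tau=\tau_n:=n^{2/3}A^{-C_2},
\]
where $C_2$ is a large numerical constant. We first check that cuts survive for somewhat longer than $\tau$.

\begin{lemma}[Cuts persist]\label{lem:persist}
Let $X^{(n_0)}$ be regular and let $k\le3A_{n_0}^2$ be an $8$-cut of $\lambda^{(n_0)}$. Conditionally on $X^{(n_0)}$, w.v.h.p.\ $k$ is a $2$-cut of $\lambda^{(n)}$ for all $n\in[n_0,n_0+2A_{n_0}\tau_{n_0}]$ before the next irregular level.
\end{lemma}

\begin{proof}
Freeze $A$ and $s_k$ at level $n_0$; they change only by a factor $1+o(1)$. Put $\kappa=A^2/s_k$, let $2\sqrt{n_0}+v$ be the midpoint of the gap, and set
\[
\Theta_n:=\sum_{i\le k}\ee^{-\kappa(\lambda^{(n)}_i-2\sqrt n-v)}+\sum_{i>k}\ee^{\kappa(\lambda^{(n)}_i-2\sqrt n-v)}.
\]
Then $\Theta_{n_0}\le n_0\ee^{-4A}$, and $k$ is a $2$-cut whenever $\Theta_n\le\ee^{-2A}$. Suppose that this holds at a regular level $n$, and choose a cut $k'\in[k+A^2,k+2A^2]$. By interlacing and rigidity, each term of $\Theta_{n+1}$ with $i>k'$ is at most $\ee^{-A^2}$. For the blocks $I=(0,k]$ and $I=(k,k']$ and typical $(w,h)$, Lemma~\ref{lem:block} and the Golden--Thompson inequality $\Tr\ee^{Y+Y'}\le\Tr\ee^Y\ee^{Y'}$ give
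\[
\sum_{i\in I}\ee^{\pm\kappa\lambda_i^{(n+1)}}\le\sum_{i\in I}\ee^{\pm\kappa\lambda_i^{(n)}}\Big(1\pm\frac{\kappa\omega_i}{\sqrt n}+\OA(n^{-2/3})\Big),
\]
because $\kappa/\sqrt n\preceq n^{-1/3}$. Now $\E\omega_i=1+\OA(n^{-1/3})$ and $2\sqrt{n+1}-2\sqrt n=n^{-1/2}+\OO(n^{-3/2})$. So the conditional expectation of $\Theta_{n+1}$ on the typical event is at most $(1+\OA(n^{-2/3}))\Theta_n+n\ee^{-A^2}$. For large $C_2$, the product of $2A\tau$ such factors is at most $2$. By the maximal inequality for nonnegative supermartingales, $\Theta_n$ exceeds $\ee^{-2A}$ with negligible probability.
\end{proof}

\begin{proposition}[One steered step]\label{prop:steer}
For sufficiently large $C_2$ there is $C_0$ such that the following holds for small $\epsilon$. Let $X^{(n)}$ be regular with spectrum $\lambda$. Let $\mu=\lambda-\delta$ be rigid, with $\|\delta\|_\infty\le\Delta=B/\sqrt n$ and $1\le B\le n^{1/9}$. Let $k<K\le4A^2$ be $2$-cuts of $\lambda$, so that $(0,k]$ and $(k,K]$ are blocks of both $\lambda$ and $\mu$. Then, conditionally on $X^{(n)}$, the pair $(a,h)$ can be coupled with a pair $(g,\wt h)$ that satisfies \textnormal{(S1)--(S3)} with $\nu=n^{1/12}$, and such that w.v.h.p.
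\begin{equation}\label{steer}
\omega_i(\mu,g,\wt h)=\Big(1+\frac{\sqrt n\,\delta_i}{\tau}\Big)\,\omega_i(\lambda,w,h)\qquad\text{for all } i\le K.
\end{equation}
\end{proposition}

We call such a step \emph{exceptional} if \eqref{steer} fails or one of the two pairs is not typical for the two blocks. This has negligible probability. Let $I$ be one of the blocks. In a step that is not exceptional, the two matrices in Lemma~\ref{lem:block}(b) differ by $\diag\delta_I+E$, where $E_{ii}=-\delta_i\omega_i/\tau$ and $\|E\|_{\rm HS}\preceq\|\delta_I\|_2/\tau$. By the Hoffman--Wielandt inequality, the new differences $\delta'$ satisfy
\[
\|\delta_I'\|_2^2\le\sum_{i\in I}\delta_i^2\Big(1-\frac{2\omega_i}\tau+\OA(\tau^{-2})\Big).
\]
Since $\E\omega_i=1+o(1)$, we obtain two conclusions:
\begin{equation}\label{contract}
\E\big[\|\delta'_I\|_2^2\,;\ \text{not exceptional}\big]\le(1-\tau^{-1})\|\delta_I\|_2^2,\qquad\text{and}\qquad \delta_I=0\ \Longrightarrow\ \delta_I'=0,
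\end{equation}
the latter in every step that is not exceptional.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Fix a large $N_1$, and use \eqref{param} with $N=\lfloor N_1^{1/20}\rfloor$ and $\nu=n^{1/12}$. If $\epsilon$ is a small enough numerical constant, then $B_n\le n^{1/9}$ and $r_n\le n^{-13/24}$ for $n\ge N_1$.

\smallskip
\emph{Step 1: Construction.} Up to level $N_1$, define $\mu^{(n)}$ as in the proof of Theorem~\ref{thm:strong}. Divide the later levels into epochs $[n_j,n_{j+1})$, where $n_1=N_1$ and $n_{j+1}=n_j+\lceil A_{n_j}\tau_{n_j}\rceil$. At level $n_j$ choose $8$-cuts $k_j\in[A^2,\frac32A^2]$ and $K_j\in[2A^2,3A^2]$ of $\lambda^{(n_j)}$. Note that $k_j\le K_{j-1}$ for $j\ge2$. During the epoch apply Proposition~\ref{prop:steer} with these cuts, with one modification at $n=n_j$ that we describe below.

Let $\ft$ be the first $n\ge N$ at which $X^{(n)}$ is not regular, or $\mu^{(n)}$ is not rigid, or $n\ge N_1$ and one of the following occurs:
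\begin{itemize}
\item[(F1)] the previous step was exceptional, or one of the current indices $k_j,K_j$ is not a $2$-cut of $\lambda^{(n)}$;
\item[(F2)] two coordinates of $\mu^{(n)}$ are closer than $n^{-10}$;
\item[(F3)] $n=n_j$ with $j\ge2$, and $\max_{i\le K_{j-1}}|\delta_i^{(n)}|>\ee^{-A/4}$.
\end{itemize}
From level $\ft\wedge\fe$ on, we drive $\mu$ by independent samples of $\G_n$.

The modification removes the tiny differences allowed by (F3). At $n=n_j<\ft\wedge\fe$ with $j\ge2$, let $\mu^\sharp$ be obtained from $\mu=\mu^{(n)}$ by replacing its first $K_{j-1}$ coordinates with those of $\lambda^{(n)}$. Apply Proposition~\ref{prop:steer} to $\mu^\sharp$ to get $(g^\sharp,h^\sharp)$, and put $\mu^{(n+1)}=\Psi(\mu^\sharp,g^\sharp,h^\sharp)$. This is again a step from $\mu$, whose secular function is
\[
F^\sharp(z)\prod_{i\le K_{j-1}}\frac{z-\mu_i^\sharp}{z-\mu_i}=:z-\wt h-\sum_i\frac{g_i}{z-\mu_i}.
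\]
Computing residues on circles of radius $n^{-10}/2$ around the $\mu_i$ shows that $(g,\wt h)$ is an affine function of $(g^\sharp,h^\sharp)$. Its coefficients differ from those of the identity by at most $n^C\ee^{-A/4}$. Such a map moves $\G_n$ negligibly in total variation. Indeed, w.v.h.p.\ under $\G_n$ all weights lie in $[\ee^{-A/8},A]$ and $|h|\le A$, and there the partial derivatives of the log-density are $\OO(\ee^{A/8})$. Hence (S1)--(S3) hold for $(g,\wt h)$ after increasing $C_0$ by one. On the negligible event that some $g_i$ is negative, we use $g=(1,\dots,1)$ and $\wt h=0$ instead and declare the step exceptional.

\smallskip
\emph{Step 2: The law of $\mu$.} Suppose that $P\approx_rQ$ with $1/n\le r\le1/4$. Testing with the sets where $\dif P/\dif Q>1+2r$ and where $\dif P/\dif Q<1-2r$ shows that both are negligible under $P$ and $Q$. So $P$ is at negligible distance from a law with density $1+\OO(r)$ relative to $Q$, whose relative entropy is $\OO(r^2)$.

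For $n<N_1$, the conditional law of $\mu^{(n+1)}$ given $\mu^{(1)},\dots,\mu^{(n)}$ is the Gaussian transition kernel. For $n\ge N_1$ it is $\approx_{r_n}$ that kernel, by (S1) and mixing. The chain rule for relative entropy and Pinsker's inequality give
\begin{equation}\label{TVmu}
d_{\rm TV}\big((\mu^{(n)})_{n\ge1},\ \text{Gaussian minor process}\big)\lesssim\Big(\sum_{n\ge N_1}r_n^2\Big)^{1/2}\lesssim N_1^{-1/24}.
\end{equation}

\emph{Step 3: The construction rarely stops.} By Proposition~\ref{prop:stab}, $\Prob[\fe<\ft]$ is negligible in $N_1$. Consider next the event $\{\ft\le\fe,\ \ft<\infty\}$. Irregularity of $X$ and (F1) contribute negligibly, the latter by Lemma~\ref{lem:persist}. By \eqref{contract}, the mean of $\sum_{i\le K_j}\delta_i^2$ shrinks by a factor $\ee^{-(1+o(1))A}$ during the $j$-th epoch, as long as the construction runs. So (F3) contributes negligibly by Markov's inequality.

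For the Gaussian ensembles, an interval $J$ contains two eigenvalues of $n^{-1/2}X^{(n)}$ with probability $\OO((n|J|)^2)$, see \cite{APSSS}. Hence (F2) has probability $\OO(n^{-3})$ at level $n$ for the Gaussian process. By \eqref{TVmu}, (F2) and the failure of rigidity of $\mu$ together contribute $\OO(N_1^{-1/24})$. We conclude that $\Prob[\ft\wedge\fe<\infty]\lesssim N_1^{-1/24}$.

\smallskip
\emph{Step 4: Conclusion.} Suppose that $\ft\wedge\fe=\infty$, and let $j\ge2$. At level $n_j$ the vector $\mu^\sharp$ agrees with $\lambda^{(n_j)}$ on the block $(0,k_j]$. By \eqref{contract}, $\delta_i^{(n)}=0$ for $i\le k_j$ and $n_j<n\le n_{j+1}$. In particular, $\lambda_i^{(n)}=\mu_i^{(n)}$ for all $n\ge2N_1$ and $i\le n^\epsilon$. Together with \eqref{TVmu}, this shows that the law of
\[
\big(\lambda_i^{(n)}:\ n\ge2N_1,\ i\le n^\epsilon\big)
\]
is within $\OO(N_1^{-1/24})$ of its Gaussian counterpart in total variation, for every large $N_1$.

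Goldstein's maximal coupling theorem \cite{Gold} (see also \cite[Chapter 4]{Thor}) states that two random sequences $Y,Y'$ in a Polish space have one coupling under which, for all $N$,
\[
\Prob[Y_n\ne Y_n'\text{ for some }n\ge N]=d_{\rm TV}\big((Y_n)_{n\ge N},(Y_n')_{n\ge N}\big).
\]
Apply it to the vectors of the top $n^\epsilon$ eigenvalues, and sample the two arrays from their conditional laws. This proves the theorem with $c=\epsilon$.
\end{proof}

\section{Martingale embedding: Proof of Proposition \ref{prop:row}}\label{sec:row}

We prove a slightly more general statement, which is used again in Section~\ref{sec:steer}.

\begin{lemma}\label{lem:embed}
Let $c_1,\dots,c_n$ be independent centred random vectors in $\R^m$, $m\le4$, with identity covariance and uniformly bounded moments of every order. Let $O$ be an orthogonal matrix of size $mn$. Then $\xi=O(c_1,\dots,c_n)$ can be coupled with a standard Gaussian vector $\gamma$, independently of $\epsilon$, so that the following holds. If the entries of $O$ are $\OA(n^{-1/2})$, then for all $\alpha\le mn$ and $f\in\C^{mn}$,
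\[
\E(\xi_\alpha-\gamma_\alpha)^2\preceq\frac\alpha n,\qquad
\E\Big|\sum_\alpha f_\alpha(\xi_\alpha^2-\gamma_\alpha^2)\Big|^2\preceq\sum_\alpha\frac\alpha n|f_\alpha|^2 .
\]
\end{lemma}

To deduce Proposition~\ref{prop:row}, take $c_l=\sqrt\beta a_l\in\R^\beta$, and let $O$ be the real form of $U^*$ with its rows ordered by increasing $\theta_j$. The coordinates belonging to $u_j$ then have $\alpha/n\lesssim\theta_j^3\le\theta_j^2$. The variable $\wt h$ is sampled independently.

\begin{proof}[Proof of Lemma \ref{lem:embed}]
\emph{Step 1: Embedding one entry.} Let $(\pi_t)_{t\ge0}$ be the Fleming--Viot process on $[0,1]$ without mutation or selection, started from Lebesgue measure \cite{EK}. It takes values in probability measures, and for continuous $\psi$ the process $\pi_t(\psi)$ is a continuous martingale with bracket $\int_0^t\mathrm{Var}_{\pi_s}(\psi)\,\dif s$. Since $\E\pi_t$ is Lebesgue measure, Doob's inequality extends this to $\psi\in L^4$.

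Choose $\psi:[0,1]\to\R^m$ with the law of $c_l$. Put $M_t=\pi_t(\psi)$ and $\Sigma_t=\mathrm{Cov}_{\pi_t}(\psi)$, so that $\dif\langle M\rangle_t=\Sigma_t\dif t$. From $\Sigma_t=\pi_t(\psi\psi^T)-M_tM_t^T$ we get $\E\Sigma_t=\mathrm{Id}-\int_0^t\E\Sigma_s\dif s$. Hence
\begin{equation}\label{Sigma}
\E\Sigma_t=\ee^{-t}\,\mathrm{Id},\qquad\E\|\Sigma_t\|^p\le\E|c_l|^{2p},\qquad\E\|\Sigma_t\|^2\lesssim\ee^{-t/2},
\end{equation}
where the second bound is Jensen's inequality and the third follows by interpolation. For Lipschitz $f$ we have $|\E f(M_t)-\E\pi_t(f\circ\psi)|\lesssim\ee^{-t/2}$, so $M_\infty$ has the law of $c_l$.

\smallskip
\emph{Step 2: The coupling.} Take independent embeddings $M^l$ of the $c_l$, and put $\xi_t=O(M_t^1,\dots,M_t^n)$. Its bracket has density $\Gamma_t=\sum_lO_l\Sigma_t^lO_l^T$, where $O_l$ is the $l$-th group of $m$ columns of $O$. Thus $\E\Gamma_t=\ee^{-t}\mathrm{Id}$. Let $T_t$ be the lower triangular Cholesky factor of $\Gamma_t$. On an enlarged space there is a standard Brownian motion $W$ with $\dif\xi_t=T_t\dif W_t$. Define $\gamma_t=\int_0^t\ee^{-s/2}\dif W_s$ and $\gamma=\gamma_\infty$.

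A superscript $k$ will denote the upper left $k\times k$ corner. By triangularity, $T_t^k$ is a Cholesky factor of $\Gamma_t^k$. We claim that
\begin{equation}\label{chol}
\int_0^\infty\big(\E\|T_t^k-\ee^{-t/2}\|^4\big)^{1/2}\dif t\preceq\frac kn.
\end{equation}
The matrix $\Gamma_t^k$ is a sum of independent positive matrices. After a negligible truncation, their norms are at most $R=A^Ck/n$. The matrix Bernstein inequality \cite{Tropp} gives $\|\Gamma_t^k-\ee^{-t}\|\le A(\sqrt{R\ee^{-t}}+R)$ w.v.h.p. If $\ee^{-t}\le A^4R$, then both $\|T_t^k\|$ and $\ee^{-t/2}$ are $\OA(\sqrt R)$.

If $\ee^{-t}>A^4R$, write $\ee^t\Gamma_t^k=1+Y$ and $\ee^{t/2}T_t^k=1+S$. Then $\|Y\|\le2A\sqrt{R\ee^t}\le2/A$ and $S+S^T=Y-SS^T$. Triangular truncation has norm $\OO(\log n)$ with respect to the operator norm \cite{KP}, so $\|S\|\lesssim(\|Y\|+\|S\|^2)\log n$. By continuity along the path $1+uY$, $0\le u\le1$, this forces $\|S\|\lesssim\|Y\|\log n$. In both cases the integrand in \eqref{chol} is $\OA(k/n)$. By \eqref{Sigma} it is also at most $n^C\ee^{-t/4}$, which proves \eqref{chol}.

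\smallskip
\emph{Step 3: The estimates.} It\^o's isometry and \eqref{chol} give $\sup_t\E(\xi_{t,\alpha}-\gamma_{t,\alpha})^2\preceq\alpha/n$. For the second bound we may assume, by dyadic decomposition, that $f$ is real and supported on $k/2<\alpha\le k$. Viewing $f$ as a diagonal matrix, It\^o's formula reads
\[
\xi^Tf\xi-\gamma^Tf\gamma=2\int_0^\infty\big(T_t^Tf\xi_t-\ee^{-t/2}f\gamma_t\big)\cdot\dif W_t+\sum_l\Tr\Big[O_l^TfO_l\Big(\int_0^\infty\Sigma_t^l\,\dif t-\mathrm{Id}\Big)\Big].
\]
The first integrand has norm at most $\|T_t^k-\ee^{-t/2}\|\,|f\xi_t|+\ee^{-t/2}|f(\xi_t-\gamma_t)|$, and $\E|f\xi_t|^4\lesssim\|f\|_2^4$. So the stochastic integral has variance $\OA(\|f\|_2^2k/n)$. The last sum has independent centred terms of $L^2$ norm $\OA(\|f\|_1/n)$. Its variance is $\OA(\|f\|_1^2/n)=\OA(\|f\|_2^2k/n)$.
\end{proof}

\section{Stability estimate: Proof of Proposition \ref{prop:stab}}\label{sec:stab}

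We first show that local averages of $\delta$ are much smaller than $\Delta$. We then show that this pulls the largest $|\delta_i|$ down. We write the arguments for the upper edge. The lower edge is treated by changing the signs of $\lambda,\mu,h,\wt h$ and reversing the order of the indices, which preserves (S1)--(S3). Note that $r\le n^{-1/5}$ for small $\epsilon$.

\subsection{Mesoscopic averages}
With principal logarithms, put
\[
\D_n(z):=\sum_{j\le n}\Big(\log\big(z-\lambda_j^{(n)}\big)-\log\big(z-\mu_j^{(n)}\big)\Big).
\]

\begin{lemma}\label{lem:meso}
Consider a level $T\ge2N$ and an index $\ell\le i\le T/2$ with $\theta_i\le\ell^{-3}$. There is a deterministic point $z$ with $\Im z\sim\ell s_i$ and $|z-q_i|\lesssim\ell s_i$ such that, w.v.h.p.\ on the event $\{T<\ft\wedge\fe\}$,
\begin{equation}\label{meso}
|\Im\D_T(z)|\le B\theta_i/A .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Characteristics.} We use the levels $T/2\le n\le T$, on which the parameters \eqref{param} vary by bounded factors. Write $q_i=2\sqrt T\cos\vartheta$, so that $\vartheta\sim\theta_i$ and $T\vartheta^3\gtrsim\ell$. Define
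\[
\zeta:=\sqrt{T+\ell/\vartheta^2}\,\ee^{\ii\vartheta},\qquad z_n:=\zeta+\frac n\zeta,\qquad t:=|\zeta|^2-n,\qquad\vartheta_n:=\vartheta+\frac tT .
\]
The point $z_T$ has the required location. From $z_n\mp2\sqrt n=(\zeta\mp\sqrt n)^2/\zeta$ and $\Im z_n=t\,\Im\zeta/|\zeta|^2$, the quantities of Lemma~\ref{lem:sums} at level $n$ and at the point $z_n$ satisfy
\begin{equation}\label{scales}
\vartheta_{z_n}\sim\vartheta_n,\qquad d\sim\frac{t\vartheta_n}{\sqrt T},\qquad L\sim t\vartheta_n^2\ge\ell,\qquad\frac L{d^2}\sim\frac Tt,\qquad\Im z_n\sim\frac{\vartheta}{\vartheta_n}\,d .
\end{equation}
Since $|1/\zeta|\ll d$, the same holds on the segment $[z_n,z_{n+1}]$.

The first four relations remain valid if $\zeta$ moves in the disc $\mathbb D_n$ of radius $ct/\sqrt T$ around its original value, for a small $c>0$. If $f$ is analytic on $\mathbb D_n$ and real on $\mathbb D_n\cap\R$, then
\begin{equation}\label{gain}
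|\Im f(\zeta)|\lesssim\frac\vartheta{\vartheta_n}\sup_{\mathbb D_n}|f| .
\end{equation}
Indeed, if $\Im\zeta$ is less than a quarter of the radius, apply Cauchy's estimate between $\zeta$ and $\Re\zeta$; otherwise $\vartheta\sim\vartheta_n$. Each term below is such a function of $\zeta$. At $n=\lceil T/2\rceil$, rigidity gives $|\D_n(z_n)|\lesssim A\sum_js_j/\sqrt T\lesssim A$ on the disc, hence $|\Im\D_n(z_n)|\lesssim A\vartheta$.

\smallskip
\emph{Step 2: The drift.} Let $n<\ft\wedge\fe$ and $z=z_{n+1}$. Expectations are conditional on $\mathcal F_n$, and all bounds in this step are uniform on $\mathbb D_n$. Write the secular function as $F=G-\varphi$, where
\[
G=z-\sum_j\frac1{z-\lambda_j},\qquad\varphi=h+\sum_j\frac{w_j-1}{z-\lambda_j},
\]
and let $\wt G,\wt\varphi$ be the same quantities for $(\mu,g,\wt h)$. We have $z-S_{n+1}(z)=\zeta$ and $|S_{n+1}-S_n|\lesssim1/d$. So Lemma~\ref{lem:sums}, \eqref{quad} and (S1) give
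\[
G,\wt G=\zeta+\OO(A/d),\qquad|\D_n'|\lesssim\frac{\Delta T}t,\qquad|\D_n''|\lesssim\frac{\Delta T}{td},\qquad|\varphi|+|\wt\varphi|\preceq\sqrt{T/t}\ \text{ w.v.h.p.}
\]
By \eqref{secular}, $\D_{n+1}(z)-\D_n(z)=\log(G-\varphi)-\log(\wt G-\wt\varphi)$. Expanding the logarithms, we get w.v.h.p.
\begin{equation}\label{incr}
\D_{n+1}(z_{n+1})-\D_n(z_n)=\Big[\D_n(z)-\D_n(z_n)+\log\frac G{\wt G}\Big]+\Big[-\frac{\varphi-\wt\varphi}\zeta+Y-\wt Y\Big]+\OA(t^{-3/2}),
\end{equation}
where $Y:=-\varphi\,(G^{-1}-\zeta^{-1})-\varphi^2/(2G^2)=\OA(1/t)$, and $\wt Y$ is defined in the same way.

Since $z-z_n=1/\zeta$ and $G-\wt G=-\D_n'(z)$, the leading terms of the first bracket cancel. What remains is
\[
\OO\Big(\frac{\sup|\D_n''|}T+\frac{A|\D_n'|}{dT}\Big)=\OO\Big(\frac{AB}{t^2\vartheta_n}\Big).
\]
For the second bracket, \eqref{quad} gives $\E\varphi=0$ and $\E\varphi^2=\frac2\beta\sum_j(z-\lambda_j)^{-2}+\OA(1)$. The same formulas with $\mu$ hold for $\wt\varphi$ under $\G_n$, and the two sums differ by $-\D_n''(z)$. By (S1), passing from $\G_n$ to the true law changes the mean of the bracket by $\OA(rt^{-1/2})$. Hence this mean is $\OA(B/(t^2\vartheta_n)+1/T+rt^{-1/2})$.

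Now use $t\vartheta_n^2\ge\ell$, $t\le T\vartheta_n$ and $T\vartheta_n^3\gtrsim\ell$. In particular,
\[
rt^{-1/2}\preceq\frac{\vartheta_n}t\,B\,(T\vartheta_n^3)^{-1/6}.
\]
We find that the first bracket, the mean of the second, and the remainder in \eqref{incr} are all $\OA(B\ell^{-1/6}\vartheta_n/t)$. By \eqref{gain} and $\sum_n1/t\lesssim\log T$, their total contribution to $\Im\D_T(z_T)$ is $\OA(B\ell^{-1/6}\vartheta)$.

\smallskip
\emph{Step 3: The martingale.} Put $f_j=\Im\frac1{\zeta(z-\lambda_j)}$ and $\wt f_j=\Im\frac1{\zeta(z-\mu_j)}$. Then
\[
\Im\frac{\varphi-\wt\varphi}\zeta=(h-\wt h)\,\Im\frac1\zeta+\sum_jf_j(w_j-g_j)+\sum_j(f_j-\wt f_j)(g_j-1).
\]
We have $|\Im\zeta^{-1}|\lesssim\vartheta/\sqrt T$ and, using \eqref{gain} for the second bound,
\[
\sqrt T\,|f_j|\lesssim\frac\vartheta{|z-\lambda_j|}+\frac{\Im z}{|z-\lambda_j|^2},\qquad
\sqrt T\,|f_j-\wt f_j|\lesssim\frac\vartheta{\vartheta_n}\,\frac\Delta{|z-\lambda_j|^2}.
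\]
Lemma~\ref{lem:sums} and \eqref{scales} give $\sum_j\theta_j^2f_j^2\lesssim\vartheta^2/t$ and $\sum_j(f_j-\wt f_j)^2\lesssim B^2\vartheta^2/(t\ell^2)$. By (S1), (S2) and $1/t\le\vartheta^2$, the imaginary part of the second bracket in \eqref{incr} has conditional variance $\OA((\nu^2+B^2\ell^{-2})\vartheta^2/t)$. Its size is $\OA(t^{-1/2})=\OA(\vartheta)$ w.v.h.p. Apply the Burkholder--Rosenthal inequality, with arbitrarily high moments, to the sum of the centred terms stopped at $\ft\wedge\fe$. It shows that this sum is $\OA((\nu+B/\ell)\vartheta)$ w.v.h.p.

Since $B\ge\nu\ell^6$, the three steps give $|\Im\D_T(z_T)|\preceq B\ell^{-1/6}\vartheta$. This implies \eqref{meso} if $C_1$ is large.
\end{proof}

\subsection{Maximum principle}
Put $M=M_n:=\ell^4$ and $\kappa:=M/\Delta$, and define
\[
\Phi_n:=\sum_{i\le n}\sum_\pm\exp\big(\pm\kappa\delta_i^{(n)}-M\big).
\]
Note that $\Phi_{\fe}\ge1$ if $\fe<\infty$.

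\begin{lemma}\label{lem:max}
Suppose that $2N\le n<\ft\wedge\fe$ and that \eqref{meso} holds at level $n$ for all the indices in Lemma~\ref{lem:meso}, at both edges. Then there is an event $\Omega_n$ of very high conditional probability such that
\[
\E[\Phi_{n+1}\mathbf 1_{\Omega_n}\mid\mathcal F_n]\le\Phi_n+\ee^{-M/10}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to common blocks.} The spectra $\lambda$ and $\mu$ need not have common cuts. We therefore introduce the rigid vector $\wh\lambda:=\lambda-\sigma\delta$, where $\sigma=A^{-3}$. Since $|\delta_j|\le2As_j$, every $2$-cut of $\lambda$ is a cut of $\wh\lambda$. Write $\delta^{(n+1)}=\sigma\delta^{\rm I}+(1-\sigma)\delta^{\rm II}$ with
\[
\delta^{\rm I}:=\frac{\Psi(\lambda,w,h)-\Psi(\wh\lambda,g,\wt h)}\sigma,\qquad
\delta^{\rm II}:=\frac{\Psi(\wh\lambda,g,\wt h)-\Psi(\mu,g,\wt h)}{1-\sigma}.
\]
By convexity of the exponential, the two vectors can be estimated separately. Lidskii's theorem \cite{Bhatia} says that the difference of the ordered spectra of two Hermitian matrices is majorised by the spectrum of their difference. Thus $\delta^{\rm II}$ is majorised by $(\delta,0)$, and
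\begin{equation}\label{II}
\|\delta^{\rm II}\|_\infty\le\|\delta\|_\infty,\qquad\sum_i\ee^{\pm\kappa\delta_i^{\rm II}}\le1+\sum_i\ee^{\pm\kappa\delta_i}.
\end{equation}

Using $2$-cuts of $\lambda$, partition an interval $[1,k_*]$ with $\ell^{-3}\le\theta_{k_*}\le2\ell^{-3}$ into blocks, and do the same at the lower edge. For the remaining indices, interlacing and rigidity give $|\delta_i^{\rm I}|\preceq\ell^3/\sqrt n$, hence $|\delta^{\rm I}_i|\le\Delta/4$. Let $\Omega_n$ be the event that $(w,h)$ and $(g,\wt h)$ are typical for all these blocks, with respect to $\lambda$ and $\wh\lambda$ respectively.

For a block $I$, put $\omega=\omega(\lambda,w,h)$, $\wh\omega=\omega(\wh\lambda,g,\wt h)$ and
\[
E:=\frac{\sqrt\omega\sqrt\omega^{\,T}-\sqrt{\wh\omega}\sqrt{\wh\omega}^{\,T}}{\sigma\sqrt n}.
\]
On $\Omega_n$ we have $\|E\|\preceq n^{-1/2}$, so $\kappa\|E\|\le1$. By Lemma~\ref{lem:block}(b), $\delta_I^{\rm I}$ is majorised by the spectrum of $\diag\delta_I+E$. The Golden--Thompson inequality yields
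\begin{equation}\label{GT}
\sum_{i\in I}\ee^{\pm\kappa\delta_i^{\rm I}}\le\Tr\big(\ee^{\pm\kappa\diag\delta_I}\ee^{\pm\kappa E}\big)\le\sum_{i\in I}\ee^{\pm\kappa\delta_i}\big(1\pm\kappa E_{ii}+\kappa^2\|E\|^2\big).
\end{equation}
We also obtain $\|\delta^{(n+1)}\|_\infty\le\max(\|\delta\|_\infty,\Delta/4)+\OA(n^{-1/2})$ on $\Omega_n$. If $\|\delta\|_\infty\le3\Delta/4$, this gives $\Phi_{n+1}\le\ee^{-M/10}$. From now on we assume $\|\delta\|_\infty>3\Delta/4$.

\smallskip
\emph{Step 2: Drift at nearly maximal coordinates.} Call a pair $(i,\pm)$ \emph{leading} if $\pm\delta_i\ge\|\delta\|_\infty-\Delta\ell^{-2}$. In this case $2As_i\ge\Delta/2$, so $\theta_i\le4A/B<\ell^{-3}$ and $i$ lies in a block $I$. We treat the sign $+$ at the upper edge; the other cases are symmetric. Expectations are conditional on $\mathcal F_n$ and restricted to $\Omega_n$.

By \eqref{Qexp}, $\sqrt{\omega_j}-\sqrt{\wh\omega_j}=\sqrt{w_j}-\sqrt{g_j}+\OA(\theta_i)$ for $j\in I$. So (S2) gives
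\begin{equation}\label{Evar}
\E\|E\|^2\preceq\nu^2\theta_i^2/n .
\end{equation}
Put $c_{ij}:=\big((\lambda_i-\lambda_j)(\wh\lambda_i-\wh\lambda_j)\big)^{-1}>0$ for $j\notin I$. From \eqref{Eomega}, \eqref{mdiff}, (S3) and $r\preceq B\theta_i^2$ we get
\begin{equation}\label{Edrift}
\E E_{ii}\le-\frac{m_i\wh m_i}n\Big(\delta_i+\sum_{j\notin I}c_{ij}(\delta_i-\delta_j)\Big)+\OA\Big(\frac{\theta_i^2+B\theta_i^3}{\sqrt n}\Big),\qquad m_i\wh m_i=1+o(1).
\end{equation}

Let $z$ be the point of Lemma~\ref{lem:meso} for the index $i'=\max(i,\lceil\ell\rceil)$, and put $\eta=\Im z\sim\ell s_{i'}$. Then $|z-q_i|\lesssim\eta$. By the first claim of Lemma~\ref{lem:sums},
\[
\Im\D_n(z)=\sum_jp_j\delta_j,\qquad p_j:=\int_0^1\frac{\eta\,\dif u}{|z-\mu_j-u\delta_j|^2}\sim\frac\eta{|z-q_j|^2},\qquad c_{ij}\gtrsim\frac{p_j}\eta .
\]
The indices $j\in[i',i'+\ell]$ show that $\sum_jp_j\gtrsim\ell/\eta$. On the other hand, $\sum_{j\in I}p_j\lesssim A^2/\eta$, and \eqref{meso} reads $|\sum_jp_j\delta_j|\lesssim\Delta\ell/(A\eta)$. Therefore
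\[
\sum_{j\notin I}c_{ij}\big(\|\delta\|_\infty-\delta_j\big)\gtrsim\frac1\eta\sum_{j\notin I}p_j\big(\|\delta\|_\infty-\delta_j\big)\gtrsim\frac{\Delta\ell}{\eta^2}\gtrsim\frac{\Delta n\theta_i^2}\ell .
\]
By Lemma~\ref{lem:block}(a), replacing $\|\delta\|_\infty$ with $\delta_i$ on the left costs $\OA(\Delta n\theta_i^2\ell^{-2})$. Combining this with \eqref{Evar} and \eqref{Edrift}, we obtain for large $C_1$
\begin{equation}\label{neg}
\kappa\,\E E_{ii}+\kappa^2\,\E\|E\|^2\le M\theta_i^2\Big(-\frac{2c}\ell+\OA\Big(\frac1{\ell^2}+\frac1B+\theta_i+\frac{M\nu^2}{B^2}\Big)\Big)\le-\frac{cM}{\ell\,n^{2/3}}.
\end{equation}

\emph{Step 3: Summation.} A pair that is not leading contributes at most $\ee^{-\ell^2}\Phi_n$ to $\Phi_n$, and its factor in \eqref{GT} is at most $3$. Replacing the parameters $\kappa,M$ of level $n$ by those of level $n+1$ changes each term of $\Phi_{n+1}$ by a factor $1+\OO(M/n)$. Hence \eqref{II}, \eqref{GT} and \eqref{neg} give
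\[
\E[\Phi_{n+1}\mathbf 1_{\Omega_n}\mid\mathcal F_n]\le\Big(1+\frac{CM}n\Big)\Big(1-\frac{c\sigma M}{2\ell\,n^{2/3}}+4n\ee^{-\ell^2}\Big)\Phi_n+Cn\,\ee^{-3M/4}.
\]
For small $\epsilon$ we have $\ell/\sigma\ll n^{1/3}$, so the coefficient of $\Phi_n$ is at most one.
\end{proof}

\subsection{Concluding the proof}
If $N\le n\le2N$ and $n<\ft$, rigidity gives $\|\delta\|_\infty\le2An^{-1/6}\le\Delta/4$. So on $\{\fe<\ft\}$ we have $\fe>2N$ and $\Phi_{2N}\le\ee^{-M_{2N}/10}$. Follow $\Phi_n$ from level $2N$ on the event $\{2N<\ft\}$. Stop it at $\ft\wedge\fe$, and set it to zero after the first failure of \eqref{meso} or of $\Omega_n$. By Lemma~\ref{lem:max}, the sum of this process and $\sum_{m\ge n}\ee^{-M_m/10}$ is a nonnegative supermartingale. Its initial value is negligible in $N$, so it reaches $1$ with negligible probability. The failures of \eqref{meso} and of $\Omega_n$ also have negligible total probability. This proves Proposition~\ref{prop:stab}. \qed

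\section{One steered step: Proof of Proposition \ref{prop:steer}}\label{sec:steer}

Throughout this section we condition on $X^{(n)}$ and put $\theta:=n^{-1/3}$. For $i\le K$, let $I(i)$ be the block containing $i$. We identify $\mathbf F$ with $\R^\beta$, scaled so that a standard Gaussian variable in $\mathbf F$ becomes a standard Gaussian vector. Thus $\mathbf F^K=\R^d$ with $d=\beta K\le8A^2$. For a coordinate $u_i\in\mathbf F$, the symbol $|u_i|$ keeps its meaning as the modulus in $\mathbf F$. Let $\rho$ be the standard Gaussian density on $\R^d$.

We shall use the following elementary formula. Let $Z$ have density $\rho$, and let $Y:[-3A,3A]^d\to\R^d$ have $C^2$ norm $\eta\le A^{-C}$ for a large $C$. Then, uniformly over measurable $0\le f\le1$,
\begin{equation}\label{change}
\begin{split}
&\E\big[f(Z+Y(Z));\,\|Z\|_\infty\le2A\big]\\
&\qquad=\int_{[-A,A]^d}f\,\big(\rho-\dv(\rho Y)+\OA(\eta^2)\rho\big)+\text{negligible}.
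\end{split}
\end{equation}
Indeed, $\mathrm{Id}+Y$ is injective and its inverse is $u-Y(u)+\OA(\eta^2)$. It remains to expand $\rho$ and the Jacobian to first order.

\subsection{Extracting a Gaussian vector}
By \eqref{doeblin}, there is a fixed $p\in(0,1)$ such that the law of each $a_l$ dominates $p$ times a translate of the probability density $\psi(x)\propto\exp(-1/(p_0^2-|x|^2))\mathbf 1(|x|<p_0)$. We use the reverse heat flow of \cite{EPRSY}. Put $\varrho=1/A$, let $\mathcal L$ be half the Laplacian, and set $\psi_J=\sum_{j<J}(-\varrho^2\mathcal L)^j\psi/j!$. Then $\|\ee^{\varrho^2\mathcal L}\psi_J-\psi\|_1=\OO_J(\varrho^{2J})$. Each $\mathcal L^j\psi/\psi$ has all moments under $\psi$, so by Markov's inequality the negative part of $\psi_J$ also has mass $\OO_J(\varrho^{2J})$. Let $J$ tend to infinity slowly enough with $n$. Then $a$ can be coupled to agree w.v.h.p.\ with a vector
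\begin{equation}\label{split}
c+\varrho\,\Pi y,\qquad\Pi=\diag(\chi_1,\dots,\chi_n).
\end{equation}
Here $y$ is a standard Gaussian vector in $\mathbf F^n$. The pairs $(c_l,\chi_l)$ are independent of each other and of $y$, each $\chi_l$ is Bernoulli with parameter $p$, and $c_l$ has bounded moments and satisfies $|c_l|\le A$. We replace $a$ by \eqref{split}. This changes its first two moments by negligible amounts, which we ignore.

Let $U_K=(u_1,\dots,u_K)$ and $\Sigma=U_K^*\Pi U_K$. By Hoeffding's inequality and delocalisation, w.v.h.p.
\begin{equation}\label{overlap}
\langle u_i,\Pi u_j\rangle=p\,\mathbf 1(i=j)+\OA(n^{-1/2})\qquad\text{for all }i,j\le n,
\end{equation}
and the event $\mathcal G=\{\Sigma\ge p/2\}$ fails with probability at most $\ee^{-\sqrt n}$. On $\mathcal G$, write $y=y^\perp+\Pi U_K\Sigma^{-1/2}Z$, where $y^\perp$ is orthogonal to the range of $\Pi U_K$. Then $Z$ is a standard Gaussian vector in $\mathbf F^K$, independent of $(c,\chi,y^\perp,h)$, and
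\begin{equation}\label{xi}
\xi:=U_K^*a=b+\varrho\,\Sigma^{1/2}Z,\qquad b:=U_K^*c .
\end{equation}

Freeze all variables except $Z$. The weights $w_j$ are quadratic polynomials in the $d$ real coordinates of $Z$. We let these coordinates range over the complex polydisc $\mathbb B=\{\|Z\|_\infty\le4A\}$. By \eqref{overlap}, each $w_j$ with $j>K$ varies by $\OA(n^{-1/2})$ on $\mathbb B$. So, by Lemma~\ref{lem:block}(a), w.v.h.p.\ in the frozen variables the pair $(w,h)$ is typical on all of $\mathbb B$. For real $Z$ we then have $\omega_i=m_i|V_i|^2$, where by \eqref{Qexp}
\begin{equation}\label{V}
V_i:=\xi_i\Big(\frac{\sqrt n}{m_iQ(\lambda_i)}\Big)^{1/2}=\xi_i+W_i+\OA(\theta^2),\qquad W_i:=\frac{\xi_i\,\varphi_{I(i)}(\lambda_i)}{2\sqrt n}=\OA(\theta).
\end{equation}
All terms are analytic on $\mathbb B$. By Cauchy's estimate, their first and second derivatives obey the same bounds on $[-3A,3A]^d$.

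\subsection{A local limit theorem for the effective weights}
For $m\in(0,\infty)^K$, let $\G^m$ be the law of $(m_ig_i)_{i\le K}$ under $\G_n$.

\begin{lemma}\label{lem:LLT}
The vector $\omega=(\omega_i(\lambda,w,h))_{i\le K}$ satisfies $\mathrm{Law}(\omega)\approx_{\OA(\theta^2)}\G^m$.
\end{lemma}

\begin{proof}
Let $\pi(u)$ and $\mathbf w(u)$ be the densities of $\Prob[\xi\in\dif u,\mathcal G]$ and $\E[W;\xi\in\dif u,\mathcal G]$. Apply \eqref{change} with $Y=\varrho^{-1}\Sigma^{-1/2}(V-\xi)$, and average over the frozen variables. Since $W$ is a polynomial in $Z$ with polynomially bounded moments, the restrictions to events of very high probability can be removed from the first order term. For $0\le f\le1$ supported in $[-A,A]^d$, we get
\begin{equation}\label{fV}
\E f(V)=\int f\,\big(\pi-\dv\mathbf w+\OA(\theta^2)\pi\big)+\text{negligible}.
\end{equation}
The restriction on the support is harmless, because $V\in[-A,A]^d$ w.v.h.p.

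Put $\phi_i:=\sum_{j>K}(w_j-1)/(\lambda_i-\lambda_j)$, and let $\pi_i(u)$ be the density of $\E[\phi_i;\xi\in\dif u,\mathcal G]$. We claim that on $[-A,A]^d$
\begin{equation}\label{edge}
\pi=\rho\,\big(1+P+\OA(n^{-1})\big),\qquad\pi_i=\rho\,\big(P_i+\OA(n^{-1/2})\big),
\end{equation}
where $P=\OA(n^{-1/2})$ and $P_i=\OA(1)$ are odd polynomials, and that all these bounds hold for the first derivatives as well.

\smallskip
\emph{Step 1: Proof of \eqref{edge}.} In real coordinates, $\xi=Oa$ with $OO^T=\mathrm{Id}$. Also $\phi_i=a^TRa-\Tr R$ for a symmetric $R$ with $RO^T=0$ and $\Tr|R|\preceq\sqrt n$. Let $v\in\C^d$ with $|v|\le A^6$. The components $v_l\in\C^\beta$ of $O^Tv$ are $\OA(n^{-1/2})$. Expanding each $\log\E\ee^{v_l\cdot a_l}$ to third order gives
\[
\E\,\ee^{v\cdot\xi}=\ee^{v\cdot v/2}\big(1+\wh P(v)+\OA(n^{-1})\big),
\]
where $\wh P=\OA(n^{-1/2})$ is a homogeneous cubic. Under the complex product measure obtained by tilting with $\ee^{v\cdot\xi}/\E\ee^{v\cdot\xi}$, the vector $a_l$ has mean $v_l+e_l$ with $e_l=\OA(n^{-1})$. Its covariance is $\mathrm{Id}+L_l(v)+\OA(n^{-1})$, where $L_l=\OA(n^{-1/2})$ is linear in $v$. Since $RO^T=0$,
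\[
\frac{\E\,\phi_i\ee^{v\cdot\xi}}{\E\,\ee^{v\cdot\xi}}=e^TRe+\sum_l\Tr\big(R_{ll}L_l(v)\big)+\OA\Big(\frac{\Tr|R|}n\Big)=\wh P_i(v)+\OA(n^{-1/2}),
\]
with a linear function $\wh P_i=\OA(1)$.

For $u\in[-A,A]^d$, Fourier inversion along $v=u+\ii t$ reads
\[
\pi(u)=(2\pi)^{-d}\int_{\R^d}\ee^{-v\cdot u}\,\E[\ee^{v\cdot\xi};\mathcal G]\,\dif t .
\]
The same formula holds for $\pi_i$, and a derivative in $u$ only inserts a coordinate of $-v$. Integrating over $Z$ in \eqref{xi} first, we bound each of these integrands by $n^C(1+|t|)^3\exp(CA^4-p\varrho^2|t|^2/4)$. So the region $|t|\ge A^5$ is negligible even relative to $\rho(u)\ge\ee^{-CA^4}$. In the region $|t|\le A^5$, removing $\mathcal G$ costs at most $\exp(A^C-\sqrt n/4)$. We insert the two expansions there and use $\ee^{-v\cdot u+v\cdot v/2}=\ee^{-|u|^2/2-|t|^2/2}$. The Gaussian average over $t$ maps odd polynomials in $v$ to odd polynomials in $u$. This proves \eqref{edge}.

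\smallskip
\emph{Step 2: Cancellations.} We have
\[
2\sqrt n\,W_i=\xi_i\,h+\xi_i\,\phi_i+\xi_i\sum_{j\le K,\ j\notin I(i)}\frac{|\xi_j|^2-1}{\lambda_i-\lambda_j}.
\]
The first term contributes nothing to $\mathbf w$, because $h$ is centred and independent of $a$. By \eqref{edge}, the second contributes $\rho\,(\text{odd}+\OA(n^{-1}))$ to $\dv\mathbf w$. The third defines a vector field $W'(\xi)=\OA(\theta)$ that depends on $\xi$ alone. It satisfies
\[
\dv(\rho W')=-\frac{\beta\rho}{2\sqrt n}\sum_{i,j\le K,\ I(i)\ne I(j)}\frac{(|u_i|^2-1)(|u_j|^2-1)}{\lambda_i-\lambda_j}=0
\]
by antisymmetry. Hence $\dv(\pi W')=\OA(\theta n^{-1/2})\rho$. Altogether, the density in \eqref{fV} is $\rho\,(1+\text{odd}+\OA(\theta^2))$. Functions of $\omega$ are even in $V$, so the odd part does not contribute to them.
\end{proof}

The proof used only the rigidity of $\lambda$, the two cuts, the delocalisation of $U$ and \eqref{doeblin}. It therefore applies to $\mu$ with a Gaussian row and the same $U$. If $(g^\circ,h^\circ)$ has law $\G_n$ and $\wt\omega:=\omega(\mu,g^\circ,h^\circ)$, we get $\mathrm{Law}(\wt\omega)\approx_{\OA(\theta^2)}\G^{\wt m}$.

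Let $\mathcal T\omega$ denote the right-hand side of \eqref{steer}. By \eqref{mdiff} and Lemma~\ref{lem:block}(a), $|m_i-\wt m_i|\preceq B\theta^2\le B/\tau$. Changing the parameters of $\G^m$ by $\OA(B/\tau)$ multiplies its density on $[0,A]^K$ by $1+\OA(B/\tau)$. Hence
\begin{equation}\label{close}
\mathrm{Law}(\mathcal T\omega)\approx_{r_0}\mathrm{Law}(\wt\omega),\qquad r_0=\OA(B/\tau).
\end{equation}
Since $B\le n^{1/9}$, both $r_0$ and $B/\tau$ are at most $n^{-1/2}$ for small $\epsilon$.

\subsection{Concluding the proof}
By \eqref{close}, we can afford to prescribe the effective weights of $\mu$ as in \eqref{steer}. We must do this while keeping the remaining weights close to the Wigner ones.

\smallskip
\emph{Step 1: A preliminary coupling.} Let $y^\circ$ be a copy of $y$, and let $w^\circ$ be the weights of $c+\varrho\Pi y^\circ$. Put $\alpha=\sqrt{1-p\varrho^2}$. Apply Lemma~\ref{lem:embed} to the vectors $(c_l/\alpha,\chi_ly_l^\circ/\sqrt p)\in\mathbf F^2$, which have identity covariance. As the orthogonal matrix take the tensor product of $U^*$ with the rotation whose first row is $(\alpha,\varrho\sqrt p)$, with rows ordered by increasing $\theta_j$. We obtain independent standard Gaussian vectors $\gamma',\gamma''\in\mathbf F^n$ such that
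\[
\E|b-\alpha\gamma'_{\le K}|^2\preceq n^{-1},
\]
and such that \eqref{row} holds for the weights $w_j^\circ$ and $|\alpha\gamma_j'+\varrho\sqrt p\,\gamma_j''|^2$.

On $\mathcal G$, define $y$ by replacing the $Z$-component of $y^\circ$ with a fresh vector $Z$, independent of everything else. Off $\mathcal G$, put $y=y^\circ$. This preserves the law of \eqref{split}. By \eqref{overlap}, for $j>K$ both $w_j-w_j^\circ$ and $\sqrt{w_j}-\sqrt{w_j^\circ}$ are $\OA(n^{-1/2})$ w.v.h.p. Set
\[
\gamma:=\alpha\gamma'+\varrho\sqrt p\,(Z,\gamma''_{>K}),\qquad g_j^\circ:=|\gamma_j|^2,
\]
and sample $h^\circ$ independently, so that $(g^\circ,h^\circ)$ has law $\G_n$. The vector $H:=(g^\circ_{>K},h^\circ)$ does not involve $Z$. Since $n^{-1/2}\|f\|_1\lesssim(\sum_j\theta_j^2|f_j|^2)^{1/2}$, the bounds \eqref{row} hold for $w$ and $g^\circ$ on the indices $j>K$.

We claim that
\begin{equation}\label{TV}
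d_{\rm TV}\big((\mathcal T\omega,H),(\wt\omega,H)\big)\preceq n^{-1/2}.
\end{equation}
Freeze all variables except $Z$. Let $\wt V$ be defined as in \eqref{V} from $(\mu,\gamma,h^\circ)$. The vectors $\mathcal T\omega$ and $\wt\omega$ are the squared moduli of the coordinates of
\[
V':=\big((1+\sqrt n\delta_i/\tau)^{1/2}m_i^{1/2}V_i\big)_{i\le K},\qquad V'':=\big(\wt m_i^{1/2}\wt V_i\big)_{i\le K}.
\]
Replacing $\mu$ by $\lambda$ in $\wt m$ and in the first order term of $\wt V$ costs $\OA(B\theta^2)$. By \eqref{overlap}--\eqref{V}, w.v.h.p.\ we therefore have
\[
\sup_{\mathbb B}|V'-V''|\preceq\Xi:=n^{-1/2}+|b-\alpha\gamma'_{\le K}|+n^{-1/2}\sum_{i\le K}\Big|\sum_{j>K}\frac{w_j^\circ-g_j^\circ}{\lambda_i-\lambda_j}\Big| .
\]
By \eqref{row} and the last bound in Lemma~\ref{lem:block}(a), $\E\,\Xi\preceq n^{-1/2}$. Both $V'$ and $V''$ have the form $b+\varrho\Sigma^{1/2}(Z+Y(Z))$. The two maps $Y$ have $C^2$ norm $\OA(\theta+\Xi)$, and their difference has $C^2$ norm $\OA(\Xi)$. By \eqref{change}, the conditional laws of $V'$ and $V''$ are at distance $\OA(\Xi)$; this is trivial if $\Xi$ is too large for \eqref{change} to apply. Averaging proves \eqref{TV}.

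\smallskip
\emph{Step 2: The steered weights.} Given $\omega$, we sample $(g,\wt h)$ from the conditional law of $(g^\circ,h^\circ)$ given that $\wt\omega$ takes the value $\mathcal T\omega$. By \eqref{close}, $\mathrm{Law}(g,\wt h)\approx_{r_0}\G_n$, and \eqref{steer} holds w.v.h.p. On the negligible event that some coordinate exceeds $n$ in modulus, we replace the pair by $(1,\dots,1,0)$. This gives (S1) when $C_0$ is large in terms of $C_2$.

Put $\wh H=(g_{>K},\wt h)$. The laws of $(\mathcal T\omega,\wh H)$ and $(\mathcal T\omega,H)$ have the same first marginal. By \eqref{close} and \eqref{TV}, they are at distance $\OA(n^{-1/2})$. Coupling the two conditional laws given $\omega$ maximally, we can carry out the sampling so that
\[
\Prob[\wh H\ne H]\preceq n^{-1/2}.
\]

\emph{Step 3: Verification of \textnormal{(S2)}.} For $i\le K$, \eqref{steer} and \eqref{Qexp} show that $w_i-g_i$ and $\sqrt{w_i}-\sqrt{g_i}$ are $\OA(\theta)$ w.v.h.p. This suffices, since $K\preceq1$. For $j>K$ we know \eqref{row} for $w$ and $g^\circ$. On the event $\wh H\ne H$ we use that, w.v.h.p., $g_j,g_j^\circ\preceq1$ and $|\sum_{j>K}f_j(g_j-g_j^\circ)|\preceq\|f\|_2$. The resulting errors are acceptable because $n^{-1/2}\le\nu^2\theta_j^2$.

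\smallskip
\emph{Step 4: Verification of \textnormal{(S3)}.} For $i\le K$, take expectations in \eqref{steer}. By \eqref{Eomega} and $r_0\le\theta$,
\[
\E g_i-1=\frac{\sqrt n\,\delta_i}\tau+\OA(B\theta^2).
\]
If $|\delta_i|\ge\Delta/2$, the first term has modulus at least $A^{C_2}B\theta^2/2$. For large $C_2$ it dominates, so $\E g_i-1$ has the sign of $\delta_i$.

For $j>K$, put $e_j(\wt\omega):=\E[g_j^\circ-1\mid\wt\omega]$, which has mean zero. Condition on $H$ and apply \eqref{change} with $\gamma_{\le K}$ in the role of $Z$. W.v.h.p.\ in $H$, the conditional law of $\wt\omega$ is within $\OA(\theta)$ of the fixed law $\G^{(1,\dots,1)}$ in total variation. Hence $\E(g_j^\circ-1)f(\wt\omega)=\OA(\theta)$ for every $|f|\le1$, that is, $\E|e_j(\wt\omega)|\preceq\theta$. By \eqref{close}, $|\E g_j-1|\preceq r_0\theta\le\theta_j^2$. This completes the proof of Proposition~\ref{prop:steer}. \qed

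\section{Proof of Corollary \ref{cor:tail} and of the optimality claim}\label{sec:cor}

Two sequences that agree from some index on belong to the same tail events. So part (a) of the corollary follows from Theorem~\ref{thm:exact}. By Baryshnikov's theorem \cite{Bar}, the sequence of maxima in part (b) has the same joint law as $(\mu_1^{(N)})_{N\ge1}$ for the GUE array. Sampling the Brownian motions from their conditional law given this sequence proves (b). \qed

\smallskip
Finally, let the off-diagonal entries be identically distributed with $\E|x_{12}|^4\ne1+2/\beta$, which is the Gaussian value. Suppose that $\sqrt N\max_i|\lambda_i^{(N)}-\mu_i^{(N)}|\to0$ in probability under some coupling. As all eigenvalues are $\OO(\sqrt N)$ w.v.h.p., this implies
\[
\frac1N\sum_{i\le N}\Big(\big(\lambda_i^{(N)}\big)^2-\big(\mu_i^{(N)}\big)^2\Big)\longrightarrow0\qquad\text{in probability.}
\]
The sum $\sum_i(\lambda_i^{(N)})^2=\sum_{i,j\le N}|x_{ij}|^2$ has the same mean for both arrays. After centring and division by $N$, it converges in law to a normal variable with variance $2(\E|x_{12}|^4-1)$. The two variances differ, which is a contradiction. Hence the error $N^{-1/2+\epsilon}$ in Theorem~\ref{thm:strong} cannot be replaced by $o(N^{-1/2})$.

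\end{document}
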